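\documentclass[11pt, oneside]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[OT2,T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,stmaryrd}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}

\title[Partial Selmer groups and ranks over division fields]{Partial Selmer groups in the Lubin--Tate tower and ranks of elliptic curves over their division fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{introtheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
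\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\LT}{\chi_{\mathrm{LT}}}
\newcommand{\cyc}{\mathrm{cyc}}
\newcommand{\Iw}{\mathrm{Iw}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Sel}{\operatorname{Sel}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Col}{\operatorname{Col}}
\newcommand{\col}{\operatorname{col}}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\gr}{\operatorname{gr}}
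\newcommand{\ps}[1]{\llbracket #1\rrbracket}

\begin{document}
\begin{abstract}
Let $E/\QQ$ be an elliptic curve without complex multiplication and let $p\geq5$ be a prime of good supersingular reduction. We prove that the rank of $E$ over $F_n=\QQ(E[p^n])$, and even the corank of its $p^\infty$-Selmer group, is $o([F_n:\QQ])$. In contrast, the $p$-rank of the Tate--Shafarevich group is eventually at least a positive multiple of $[F_n:\QQ]$. The results are unconditional, and the proof does not use $L$-functions.
\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}

Let $E/\QQ$ be an elliptic curve without complex multiplication, let $p$ be a prime of good reduction and put $F_n=\QQ(E[p^n])$. The Galois group $G$ of $F_\infty=\bigcup F_n$ over $\QQ$ is open in $\operatorname{GL}_2(\ZZ_p)$ (cf. \cite{Ser72}), so $[F_n:\QQ]$ is a constant multiple of $p^{4n}$ for large $n$. Descent shows that the rank of $E(F_n)$ is $O(p^{4n})$. The problem of improving this bound goes back to the work of Harris \cite{Har79} at the beginning of non-commutative Iwasawa theory. If $p$ is ordinary and the Selmer group over $F_\infty$ is cotorsion over the Iwasawa algebra, then the rank is $O(p^{3n})$. This hypothesis has been verified in examples (cf. \cite{CH01}, and \cite{HL20} for refined bounds).

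At a supersingular prime this approach breaks down. There are no universal norms in the local tower (cf. \cite{CG96}), so the local condition at $p$ disappears in the limit and the Selmer group over $F_\infty$ has positive corank. Such a corank can be entirely due to rational points, as happens over anticyclotomic $\ZZ_p$-extensions (cf. \cite{Cip09}). Signed Selmer groups repair the theory over the cyclotomic extension (cf. \cite{Kob03}) and over $\ZZ_p^2$-extensions of imaginary quadratic fields in which $p$ splits (cf. \cite{LS20}). A definition over non-abelian extensions is proposed in \cite{LZ12}. For the division tower, however, we know of no non-CM curve and supersingular prime for which the order $p^{4n}$ had been improved.

Our main result is the following.

\begin{introtheorem} (cf. Theorem \ref{thm:main})
Let $E/\QQ$ be an elliptic curve without complex multiplication and let $p\geq5$ be a prime of good supersingular reduction. Then
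$$\operatorname{corank}_{\ZZ_p}\Sel_{p^\infty}(E/F_n)=o([F_n:\QQ]).$$
In particular $\operatorname{rank}E(F_n)=o([F_n:\QQ])$.
\end{introtheorem}

By \cite{Elk87} this applies to infinitely many $p$ for every such $E$. We do not obtain a power saving, and the method does not apply at ordinary primes. The theorem implies that the Tate--Shafarevich groups are very large.

\begin{introtheorem} (cf. Corollary \ref{cor:sha})
Under the same assumptions, the quotient of $\Sha(E/F_n)[p^\infty]$ by its maximal divisible subgroup needs at least $(p^{-8}-o(1))[F_n:\QQ]$ generators.
\end{introtheorem}

Locally at $p$ the division tower is a Lubin--Tate tower over $K=\QQ_{p^2}$, with group $\Gamma=o_K^\times$. The local condition is made of partially de Rham Selmer groups in the sense of Ding \cite{Din17}. Our starting point is the work of Schneider and Steingart \cite{SS26}, who show that such groups are interpolated, up to a finite-dimensional error, by a coadmissible module over the algebra of $K$-analytic distributions. This is a coherent sheaf on a connected curve $\mathfrak X$ in the character space of $\Gamma$. We construct a second interpolation, near the boundary of the whole character space, and compare the two. In the following statement $\cH_p$ is the local Iwasawa cohomology of $E$, tensored with a suitable complete field.

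\begin{introtheorem} (cf. Proposition \ref{prop:Col} and Theorem \ref{thm:signs})
There is a decomposition $\cH_p=\cL_0\oplus\cL_1$ such that $\cL_0$ (resp. $\cL_1$) interpolates the groups $H^1_f$ at characters of $\Gamma$ of even (resp. odd) conductor exponent. A subspace spanned by Iwasawa cohomology classes meets $\cL_0$ and $\cL_1$ in the same dimension. In particular no non-torsion Iwasawa class lies in $\cL_0$ or $\cL_1$.
\end{introtheorem}

On the cyclotomic and the anticyclotomic line this alternation of signs is due to Kobayashi \cite{Kob03} and to Rubin \cite{Rub87} (see also \cite{BKO21}), and there the signed subspaces are defined over the Iwasawa algebra. In two variables they are not. This failure is what replaces the non-vanishing of a $p$-adic $L$-function in our argument.

We outline the remaining steps. The primes above $p$ in $F_\infty$ correspond to different tori in $G$, and we show that the irrationalities of the signed conditions at different tori cannot cancel each other (cf. Proposition \ref{prop:hall}). Consequently a signed Selmer group can only be non-zero if too many global classes lie in a subspace which is defined by local conditions \emph{over the Iwasawa algebra}. This is an analogue of the theorems of Hall and Rado on transversals, in the form which they take for spaces of matrices (cf. \cite{Lov89}). Since $G_{F_\infty}$ acts trivially on $T_pE$, excluding such a subspace is a problem about units. The Waldschmidt--Roy theorem only gives ``half'' of Leopoldt's conjecture, but together with Poitou--Tate duality this is exactly enough (cf. Section \ref{sec:units}). Finally, in Section \ref{sec:descent} we pass from the signed Selmer groups to the finite layers.

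\section*{AI Disclosure}
This article, including its mathematical content, was written by an AI system. It has not been refereed.

\section{General notation and preliminaries}

We fix $E$ and $p$ as in Theorem 1. Let $K/\QQ_p$ be the unramified quadratic extension, with ring of integers $o$, residue field $\FF$ of order $q=p^2$ and Frobenius $\sigma$. We choose $\delta\in o^\times$ with $\sigma\delta=-\delta$. Since $a_p(E)=0$, the formal group of $E$ over $o$ is a Lubin--Tate group for the uniformiser $-p$. We can thus identify $T_pE$ with $o$ in such a way that $G_K$ acts through the Lubin--Tate character $\LT\colon G_K\twoheadrightarrow\Gamma:=o^\times$ and the decomposition group in $G$ is $D=\Gamma\rtimes\langle\sigma\rangle$. We write $K_n=K(E[p^n])$ and $V=K\otimes_{\ZZ_p}T_pE$.

Put $G_n=1+p^nM_2(\ZZ_p)$ and $S_n=G_n\cap\operatorname{SL}_2(\ZZ_p)$, and fix $n_0\geq2$ with $G_{n_0}\subset G$. We have $\Gamma=\mu\times\Gamma_1$ and $\Gamma_1=Z\times C_1$, where
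$$\mu=\mu_{q-1},\qquad Z=1+p\ZZ_p,\qquad C_j=\exp(p^j\ZZ_p\delta)=\Gamma\cap S_j.$$
For a compact group $P$ let $\Lambda(P)=o\ps P$. The generators $z=1+p$ and $c=\exp(p\delta)$ give $\Lambda(\Gamma_1)=o\ps{X,Y}$ with $X=[z]-1$ and $Y=[c]-1$. Characters are continuous and take values in finite extensions of $K$. The \emph{coordinates} of a character $\chi$ of $\Gamma$ or $\Gamma_1$ are $x=\chi(z)-1$ and $y=\chi(c)-1$.

\subsection{Iwasawa cohomology and ranks}
For a finitely generated $\Lambda(G)$-module $M$ we put
$$\rk M=\operatorname{rank}_{\Lambda(G_{n_0})}M\,/\,[G:G_{n_0}].$$
Tensoring with a $d$-dimensional representation of $G$ multiplies $\rk$ by $d$.

\begin{lem}\label{lem:harris}
Let $f$ be a morphism of perfect complexes of $\Lambda(G)$-modules. Then the rank of $H^i(K[G/G_n]\otimes^{\mathbb L}_{\Lambda(G)}f)$ is $[G:G_n]\rk(\operatorname{im}H^i(f))+O(p^{3n})$.
\end{lem}
\begin{proof}
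For finitely generated $M$ we have $\dim K[G/G_n]\otimes_{\Lambda(G)} M=[G:G_n]\rk M+O(p^{3n})$ by a theorem of Harris (cf. \cite{Har79}, \cite[Theorem 2.1]{BLLS14}). Applied to the cokernels of the differentials, this gives the dimensions of the cohomology groups of the source, the target and the cone of $f$. They determine the ranks of all maps in the long exact sequence.
\end{proof}

Let $\Sigma$ consist of $p$, $\infty$ and the bad primes. Global cohomology is always taken with ramification restricted to $\Sigma$. Local and global Iwasawa cohomology are computed by perfect complexes which commute with derived base change (cf. \cite[Proposition 1.6.5]{FK06}). Let $\Ind=\Lambda(G)\otimes_{\Lambda(D)}-$, which is an exact functor, and put
\begin{align*}
\bU_p&=H^1_{\Iw}(K_\infty,o(1)),&\bU&=\Ind\bU_p,\\
\bH_p&=H^1_{\Iw}(K_\infty,o\otimes_{\ZZ_p} T_pE),&\bH&=\Ind\bH_p.
\end{align*}
Let $\bE\subset\bU$ and $\bW\subset\bH$ be the images of the global Iwasawa cohomology of $F_\infty$. Twisting gives
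\begin{equation}\label{eq:twist}
\bH=\bU\otimes T_pE(-1),\qquad\bW=\bE\otimes T_pE(-1).
\end{equation}

For a character $\chi$ of $\Gamma$ and $h\in\bH_p$ we write $h(\chi)\in H^1(K,V\otimes\chi^{-1})$ for the specialisation. As the local $H^2_{\Iw}$ is finitely generated over $o$, the fibre of $\bH_p$ at $\chi$ equals $H^1(K,V\otimes\chi^{-1})$ for all but finitely many $\chi$. The decomposition $V|_{G_K}=\LT\oplus\LT^{-1}(1)$ induces $\bH_p=\bH^{(1)}\oplus\bH^{(2)}$. Let $e_\omega$ be the idempotent of a character $\omega$ of $\mu$. Each of $e_\omega\bH^{(1)}$, $e_\omega\bH^{(2)}$ and $e_\omega\bU_p$ has rank two over $\Lambda(\Gamma_1)$.

We will also need the following count.
\begin{lem}\label{lem:count}
Let $0\neq f\in\FF[t_1,t_2,t_3]$ and let $f_i\in\FF[t_i]$ be monic of degree $d$. Then $\dim\FF[t_1,t_2,t_3]/(f,f_1,f_2,f_3)\leq d^2\deg f$.
\end{lem}
\begin{proof}
The quotient is spanned by the monomials with all exponents $<d$ which are not divisible by the leading monomial of $f$.
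\end{proof}

\subsection{Skew fields attached to Iwasawa algebras}
Let $P\subset S_1$ be a uniform group with Lie lattice $\mathfrak p$. The ring $\FF\ps P$ is a noetherian domain whose graded ring for the maximal ideal is $\Sym(\FF\otimes\mathfrak p)$ (cf. \cite[Chapter 7]{DDMS}). If $\mathcal S\subset\FF\ps P\setminus0$ is an Ore set, then by d\'evissage so is its preimage in $\Lambda(P)/p^m$. Let $\cO_{\mathcal S}(P)$ be the projective limit of the localisations. It is $p$-adically complete and $p$-torsion free, with reduction $\FF\ps P_{\mathcal S}$. For $\mathcal S=\FF\ps P\setminus0$ we just write $\cO(P)$. Then
$$\cF(P):=\cO(P)[1/p]((X))$$
is a skew field containing $\Lambda(ZP)=\Lambda(P)\ps X$. These rings are functorial for inclusions. If $P'\subset P$ is open, then coset representatives form a basis of $\cO(P)$ over $\cO(P')$, and likewise for $\cF$. We put $Q_j=\operatorname{Frac}\Lambda(ZC_j)\subset\cF(C_j)$.

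Write $\mathfrak{sl}_2(\ZZ_p)=\ZZ_p\delta\oplus\mathfrak n$, where $\mathfrak n$ consists of the $\sigma$-semilinear maps. Fix $j\geq1$. For $k\geq j$ the group $P_k=C_jS_k$ is uniform with Lie lattice $\mathfrak p_k=p^j\ZZ_p\delta\oplus p^k\mathfrak n$, and $P_{k+1}$ is normal in $P_k$. The next lemma is a variant of a result of Ardakov \cite{Ard12}.

\begin{lem}\label{lem:intersection}
We have $\bigcap_{k}\cF(P_k)=\cF(C_j)$.
\end{lem}
\begin{proof}
By expanding in powers of $X$ and $p$ we reduce to the same statement for the skew fields $\operatorname{Frac}\FF\ps{P_k}$. Let $\xi$ lie in all of them. The set $I$ of pairs $(a,b)\in\FF\ps{S_j}^2$ with $a\xi=b$ is a left submodule, hence closed, and it contains a pair with $a\neq0$.

Choose a continuous section $s$ of $S_j\to S_j/C_j$. Write $a=\sum_uua_u$ and $b=\sum_uub_u$ with $a_u,b_u\in\FF\ps{P_k}$, where $u$ runs through representatives of $S_j/P_k$ in the image of $s$. Since $\xi\in\operatorname{Frac}\FF\ps{P_k}$ we have $(a_u,b_u)\in I$. View $a$ as a measure on $S_j$. For a locally constant $f\colon S_j/C_j\to\FF$, the sums $\sum_uf(u)a_u$ converge for $k\to\infty$ to
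$$a_f=\int f(g)\,[s(g)^{-1}g]\,da(g)\in\FF\ps{C_j}.$$
Hence $(a_f,b_f)\in I$. For a suitable $f$ we have $a_f\neq0$, and then $\xi=a_f^{-1}b_f$.
\end{proof}

\begin{lem}\label{lem:disjoint}
For $k\geq j$ there is a skew subfield $\cK\subset\cF(P_k)$ with the following properties.
\begin{enumerate}[(i)]
\item It contains $\Lambda(ZP_k)$, and it contains $\cO(\exp(\ZZ_p\xi))\ps X$ for every $\xi\in\mathfrak p_k\setminus\mathfrak p_{k+1}$.
\item If $a_1,\dots,a_m\in\cF(C_j)$ are linearly independent over $Q_j$ and $\sum a_lr_l=0$ with $r_l\in\cK$, then all $r_l$ are zero.
\end{enumerate}
\end{lem}
\begin{proof}
Put $t=[\exp(p^j\delta)]-1$. Let $\mathcal S$ be the set of non-zero elements of $\FF\ps{P_k}$ whose symbol is not divisible by the symbol of $t$. The lift of a multiplicative set of homogeneous elements is an Ore set (cf. \cite{Li96}, \cite[\S4]{AWZ08}), so $R=\cO_{\mathcal S}(P_k)\subset\cO(P_k)$ is defined. The ring $R\ps X$ is a noetherian domain, and we let $\cK$ be its skew field of fractions. For $\xi$ as in (i), the symbol of a non-zero element of $\FF\ps{\exp(\ZZ_p\xi)}$ is a scalar times a power of the linear form $\xi$. This form is not proportional to the symbol of $t$, which proves (i).

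For (ii) we can assume $r_l\in R\ps X$. View $R$ as a left $o\ps t$-module, on which $(p,t)$ is a regular sequence. A lift of a basis of $R/(p,t)R$ is a basis of $R/(p^n,t^n)R$ over $o\ps t/(p^n,t^n)$ for all $n$. Its coordinates define $o\ps t$-linear maps $\lambda_i\colon R\to o\ps t$. They are jointly injective. Indeed $\bigcap_nt^n(R/p)=0$, because symbols of elements of $R/p$ lie in the localisation of the graded ring at the prime generated by the symbol of $t$.

The $\lambda_i$ extend to $\bigcup_nt^{-n}R$, which is $p$-saturated in $\cO(P_k)$. Hence they extend to $\cO(C_j)$-linear maps on its closure $R'$, and coefficientwise to $\cF(C_j)$-linear maps $R'[1/p]((X))\to\cF(C_j)$. We obtain $\sum_la_l\lambda_i(r_l)=0$ with $\lambda_i(r_l)\in\Lambda(ZC_j)$. So $\lambda_i(r_l)=0$ for all $i$ and $l$.
\end{proof}

\section{Partial Selmer groups in the Lubin--Tate tower}

\subsection{Preliminaries on partial Selmer groups}
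Let $\theta\colon G_K\to K'^\times$ be a character and let $\tau\in\{1,\sigma\}$. We put $\CC_\tau(\theta)=\CC_p\otimes_{\tau,K}K'(\theta)$, and we say that $\theta$ has weight $0$ at $\tau$ if the Sen operator of $\CC_\tau(\theta)$ vanishes. By the theorems of Sen and Tate this semilinear representation is then trivial, and $H^1(L,\CC_\tau(\theta))$ has $K'$-dimension $[L:K]$ for every finite $L/K$. In this situation
$$\ell_\tau(\theta):=\ker[H^1(K,\theta)\to H^1(K,\CC_\tau(\theta))]$$
is the partial Selmer group $H^1_{g,\{\tau\}}$ of \cite{Din17,SS26}. The character $\LT$ has weight $0$ at $\sigma$ and weight $1$ at the identity. Recall that for de Rham $\theta$ the group $H^1_g$ is the kernel of the map to $H^1(K,\mathbf B_{\mathrm{dR}}^+\otimes\theta)$. Together with the dimension formulae of Bloch and Kato this gives, for characters $\chi$ of $\Gamma$ of finite order,
\begin{align}
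&\ell_\sigma(\LT\chi)=H^1_f(K,\LT\chi)\text{ is a line},\label{eq:BK}\\
&\ell_1(\chi)\oplus\ell_\sigma(\chi)=H^1(K,\chi)\quad\text{if }\chi\neq1.\label{eq:transversal}
\end{align}

\subsection{A ring of functions near the boundary}
Let $o^\flat$ be the ring of integers of $\CC_p^\flat$ and let $1+T=(1,\zeta_p,\dots)\in o^\flat$. The group $H_{\cyc}=G_{K(\mu_{p^\infty})}$ is the absolute Galois group of $\FF((T))$. We fix $\gamma\in G_K$ with $\chi_{\cyc}(\gamma)=1+p$. Define $\kappa,a\colon G_K\to\ZZ_p$ by $\LT(g)\in\mu\,z^{\kappa(g)}c^{a(g)}$. Then $\kappa$ is trivial on $H_{\cyc}$ and $\kappa(\gamma)=1/2$, while conjugation by $\sigma$ changes the sign of $a$.

\begin{lem}\label{lem:period}
There is $w\in T^{-1}o^\flat$ such that $gw-w=a(g)+b_g$ for $g\in G_K$, where $b_g\in\FF\ps T$ vanishes for $g\in H_{\cyc}$. Moreover $b_\gamma(0)\in\FF_p^\times\delta$, and the coefficient of $1$ when $b_\gamma\bmod T^p$ is written in the basis $((1+T)^r)_{0\leq r<p}$ is $-b_\gamma(0)$.
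\end{lem}
\begin{proof}
Equip the $p$-adic completion of $\ZZ_p((T))$ with the usual Galois action, Frobenius $\varphi$ and left inverse $\Psi$. For a unit $f$ let $\lambda(f)\in\FF_p((T))$ be the reduction of $\frac1p\log(\varphi(f)/f^p)$. Then $\lambda(T)$ has a pole of order $p-1$. A solution of $w_0^p+w_0=\lambda(T)$ therefore lies in $T^{-1}o^\flat$ but not in $\FF((T))$.

The map $b\mapsto b^p+b$ is bijective on $\FF_p\ps T$. Let $b'_g$ be the preimage of $\lambda(gT/T)$. Then $g\mapsto gw_0-w_0-b'_g$ is a cocycle of $G_{\QQ_p}$ with values in $\{\xi:\xi^p+\xi=0\}=\FF_p\delta$. Its restriction to $G_K$ is a non-zero homomorphism whose sign is changed by conjugation with $\sigma$. By class field theory it equals $\nu a$ for some $\nu\in\FF_p^\times\delta$. We put $w=w_0/\nu$ and $b_g=b'_g/\nu$.

The series $f=\gamma T/T$ has constant term $1+p$, so $\lambda(f)(0)=1$ and $b'_\gamma(0)=1/2$. It is fixed by Coleman's norm operator, so $\Psi\lambda(f)=0$. Hence $\Psi b'_\gamma=-b'_\gamma$, which gives the last claim.
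\end{proof}

Let $\beta\in\ZZ_p^\times\delta$ be a lift of $2b_\gamma(0)$ and put $\varpi=X+\beta Y$ and $\varpi'=X-\beta Y$.

\begin{defn}
Let $A^+$ be the $\varpi$-adic completion of the subring $\Lambda(\Gamma_1)[(\varpi'/\varpi)^{\pm1},p/\varpi^3]$ of $Q_1$, and let $A=A^+[1/\varpi]$. A character with coordinates $(x,y)$ is called \textbf{regular} if $|x+\beta y|=|x-\beta y|\geq|p|^{1/3}$. It has \textbf{level} $n\geq2$ if $\max(|x|,|y|)=|\zeta_{p^{n-1}}-1|$.
\end{defn}

The ring $A$ is an overconvergent analogue of the ring of the same name in \cite{BHHMS}. Its elements can be evaluated at regular characters, and the involution $\iota$ induced by inversion on $\Gamma_1$ extends to $A$. A character of finite order and conductor $p^n$ with $n\geq2$ has level $n$. It is regular because $\beta\bmod p\notin\FF_p$.

For the ring of integers $o'$ of a finite extension of $K$, let $\cO^\dagger_{o'}\subset o'\otimes_o\cO(C_1)\ps X$ be the ring of series $\sum_{i\geq0,\,l\in\ZZ}a_{il}X^iY^l$ with $a_{il}\in o'$ such that $l\geq-N(1+i+v_p(a_{il}))$ for some $N$ and all $i,l$. Such a series converges on the \emph{sector} $|x|,|p|<|y|^N<1$. The ring is stable under $\iota$ and under twisting by $o'$-valued characters of $C_1$ of finite order. Expanding in $X/Y$ gives a map $A\to\cO^\dagger:=\cO^\dagger_o$ which is compatible with evaluation on a sector.

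We say that a property holds for \emph{most} characters in a given set if it holds whenever $x$ is outside some finite set and $|y|$ is close enough to $1$, depending on $x$.

\begin{lem}\label{lem:most}
A non-zero $f\in\cO^\dagger_{o'}$ is non-zero at most characters.
\end{lem}
\begin{proof}
The coefficient of some $Y^l$ is a non-zero element of $o'\ps X$ and has finitely many zeros. For any other $x$, the series $f(x,Y)$ is non-zero, converges on an annulus $r<|Y|<1$, and has bounded coefficients in a finite extension of $K$. It thus has a dominant term for $|Y|$ close to $1$.
\end{proof}

\subsection{Signed Coleman maps}

\begin{prop}\label{prop:col}
For each character $\omega$ of $\mu$ and each $\epsilon\in\ZZ/2$ there is a $\Lambda(\Gamma_1)$-linear map $\col_\epsilon\colon e_\omega\bH^{(1)}\to A$, with non-zero image in $\cO^\dagger$, which has the following property. Let $\chi$ be regular of level $n$ with $\chi|_\mu=\omega$, and suppose that $\theta=\LT\chi^{-1}$ has weight $0$ at $\tau=\sigma^{n+\epsilon+1}$. Then $h\mapsto\col_\epsilon(h)(\chi)$ factors through a linear form on $H^1(K,\theta)/\ell_\tau(\theta)$.
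\end{prop}
\begin{proof}
We apply the method of Tate and Sen (cf. \cite{BC08}) on a circle whose radius is tied to $\varpi$.

\emph{Step 1: The period ring.} Let $\pi=[1+T]-1\in W(o^\flat)$, and make $W(o^\flat)$ an $o$-algebra through $\sigma^{\epsilon+1}$. Let $B^+$ be the $\varpi$-adic completion of
$$(A^+\otimes_oW(o^\flat))[u^{\pm1}]/(\pi^p-\varpi u)$$
and let $B=B^+[1/\varpi]$. The group $G_K$ acts $A$-linearly, with $gu=u(g\pi/\pi)^p$. Since $W(o^\flat)$ is flat over $o[\pi^p]$, the ring $B^+$ has no $\varpi$-torsion. Note that $p\in\varpi^3B^+$, so that $[T]/\pi$ is a unit of $B^+$. Define $\tilde B^+$ and $\tilde B$ in the same way from $(o^\flat)^{H_{\cyc}}$. By faithful flatness $\tilde B^+/\varpi$ injects into $B^+/\varpi$.

For an open normal subgroup $H'\subset H_{\cyc}$ there is an element of $(o^\flat)^{H'}$ of trace $T$, because $(\CC_p^\flat)^{H_{\cyc}}$ is perfect. Hence there is an element of $\pi^{-1}(B^+)^{H'}$ of trace $1$. Averaging against these elements and successive approximation give two facts. First, a continuous cocycle of $H_{\cyc}$ with values in a finite free semilinear $B^+$-module $M^+$ is the coboundary of an element of $\pi^{-1}M^+$. Second, $\pi(B^+)^{H_{\cyc}}\subset\tilde B^+$, and therefore $(B^+)^{H_{\cyc}}=\tilde B^+$.

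\emph{Step 2: An invariant basis.} Let $\Theta\colon G_K\to\Lambda(\Gamma_1)^\times$ be the character which specialises to $\LT\chi^{-1}$ for all $\chi$ extending $\omega$. Then $e_\omega\bH^{(1)}=H^1(K,\Theta)$ and
$$\Theta\equiv\theta_0\,(1+X)^{-\kappa}(1+Y)^{-a}\pmod p$$
with $\theta_0$ valued in $\FF^\times$. By Hilbert 90 there is a non-zero $t\in o^\flat$, separable over $\FF((T))$, with $\theta_0(g)g(t)=t$ for $g\in H_{\cyc}$. The element $\theta_0(\gamma)\gamma(t)/t$ lies in $\FF\ps T^\times$. Its constant term is $1$, since $\Gal(K(\mu_{p^\infty})/K(\mu_p))$ is pro-$p$. After replacing $t$ by $t^q$ it is $\equiv1\bmod T^q$. Put
$$e=[t]\sum_{i=0}^3\binom{[w]}{i}Y^i\in B(\Theta),\qquad M^+=B^+e=B^+[t].$$
Here $Y$ and $[w]Y$ lie in $\pi^{p-1}B^+$, and $\pi^{4(p-1)}\in\varpi^3B^+$ as $p\geq5$. Vandermonde's identity and Lemma \ref{lem:period} give $ge\equiv e\bmod\varpi^3M^+$ for $g\in H_{\cyc}$, and
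$$\gamma e\equiv\alpha_0e\bmod\varpi^2M^+,\qquad\alpha_0=1-X/2+b(\pi)Y,$$
where $b$ is a power series lifting $b_\gamma$. By Step 1 there is an $H_{\cyc}$-invariant basis $e'\equiv e\bmod\varpi^2M^+$ of $M^+$. We have $\gamma e'=\alpha e'$ with $\alpha\in\alpha_0+\varpi^2\tilde B^+$, and inflation--restriction gives
$$\cN:=H^1(K(\mu_p),B(\Theta))=\tilde B/(\alpha\gamma-1)\tilde B.$$

\emph{Step 3: $\cN$ is projective of rank $p-1$ over $A$.} Let $B_0=A^+\langle u^{\pm1}\rangle[\pi]/(\pi^p-\varpi u)$. For $m\geq1$ let $B_m$ be the $B_0$-span of the $[1+T]^r$, where $0<r<1$ has denominator exactly $p^m$. Then $\tilde B^+$ is the completed direct sum of the $B_m$ with $m\geq0$, and each of them is stable under $\alpha_0\gamma$.

Let $m\geq1$. For $f\in\pi^iB_0$, the operator $(\alpha_0\gamma)^{p^{m-1}}-1$ sends $f[1+T]^r$ to $k_r\pi f[1+T]^r$ modulo $\pi^{i+2}$, with $k_r\in\ZZ_p^\times$. So it is a bijection $B_m\to\pi B_m$. Its factor $\alpha_0\gamma-1$ is therefore injective on $B_m$, with image containing $\pi B_m$.

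On $B_0$ we have $\gamma\pi\equiv\pi+\varpi u(1+\pi)$ and $\gamma u\equiv u$ modulo $\varpi^2$. Hence $\alpha_0\gamma-1=\varpi\Delta$, where $\Delta$ acts on $B_0/\varpi=\bar A[u^{\pm1}][T]/(T^p)$ as
$$\bar\Delta=u\,(1+T)\tfrac{d}{dT}+f,\qquad f=(-X/2+b_\gamma Y)/\varpi,\qquad\bar A=A^+/\varpi.$$
Let $f_0$ be the coefficient of $1$ when $f$ is written in the basis $(1+T)^r$. Jacobson's formula for $p$-th powers gives
$$\bar\Delta^p-u^{p-1}\bar\Delta=f(0)^p-u^{p-1}f_0.$$
For $f$ with indeterminate coefficients this Artin--Schreier equation is irreducible, so it is the characteristic equation. Thus $\det\bar\Delta=f(0)^p-u^{p-1}f_0$. By Lemma \ref{lem:period}, the elements $f(0)$ and $f_0$ are $-1/2$ and $-\varpi'/2\varpi$ in some order. Both are units. Hence $\bar\Delta$ is injective after any base change of the noetherian ring $\bar A$, and its cokernel is finite projective of rank $p-1$ over $\bar A$. Lifting the cokernel, we find a projective $A^+$-module $P$ of rank $p-1$ and a map $i\colon P\to B_0$ such that $(\Delta,i)\colon B_0\oplus P\to B_0$ is bijective.

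Altogether $(\alpha_0\gamma-1,\varpi i)\colon\tilde B\oplus P[1/\varpi]\to\tilde B$ is bijective, and its inverse maps $\varpi\tilde B^+$ into $\tilde B^+\oplus P$. As $\alpha-\alpha_0\in\varpi^2\tilde B^+$, the map remains bijective when $\alpha_0$ is replaced by $\alpha$. So $\cN\cong P[1/\varpi]$.

\emph{Step 4: Specialisation.} Let $\chi$ be as in the statement, with values in $K'$. The composite of $\varphi^{-n}$ with Fontaine's map $W(o^\flat)\to o_{\CC_p}$ sends $\pi$ to $\zeta_{p^n}-1$, and $|\zeta_{p^n}-1|^p=|\varpi(\chi)|$. We thus obtain an equivariant map $B(\Theta)\to\CC_\tau(\theta)$. The image of $\tilde Be'$ spans $\CC_\tau(\theta)^{H_{\cyc}}$ over $K'$. Hence the map
$$K'\otimes_A\cN\to H^1(K(\mu_p),\CC_\tau(\theta))$$
is surjective. Both sides have dimension $p-1$, so it is bijective. Restriction from $K$ to $K(\mu_p)$ is injective. Therefore the fibre at $\chi$ of the natural map $H^1(K,\Theta)\to\cN$ factors through an injection of $H^1(K,\theta)/\ell_\tau(\theta)$.

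By \eqref{eq:BK} this fibre is non-zero for all but finitely many $\chi$ of finite order and level $n\equiv\epsilon$. Choose such a $\chi$ with $x=0$. We define $\col_\epsilon$ by composing with a linear form $\cN\to A$ for which the result is non-zero at $\chi$.
\end{proof}

Tate duality gives a pairing $\langle\,,\rangle\colon e_\omega\bH^{(2)}\times e_{\omega^{-1}}\bH^{(1)}\to\Lambda(\Gamma_1)$, which is perfect over $Q_1$ and satisfies $\langle h,h'\rangle(\chi)=h(\chi)\cup h'(\chi^{-1})$. We choose linearly independent $h_1,h_2\in e_{\omega^{-1}}\bH^{(1)}$ and define $\col'_\epsilon\colon e_\omega\bH^{(2)}\to A$ by
\begin{equation}\label{eq:dualcol}
\col'_\epsilon(h)=\iota(\col_\epsilon h_2)\langle h,h_1\rangle-\iota(\col_\epsilon h_1)\langle h,h_2\rangle.
\end{equation}

\begin{defn}
Let $\Col_\epsilon\colon\bH_p\to A^{2(q-1)}$ be the direct sum of the maps $\col_\epsilon$ and $\col'_\epsilon$ over all $\omega$. We put
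$$H_p=Q_1\otimes_{\Lambda(\Gamma_1)}\bH_p,\qquad\cH_p=\cF(C_1)\otimes_{Q_1}H_p,$$
and we let $\cL_\epsilon$ be the kernel of the map $\cH_p\to\cF(C_1)^{2(q-1)}$ induced by $\Col_\epsilon$.
\end{defn}
The spaces $H_p$ and $\cH_p$ do not change if $C_1$, $\Gamma_1$, $Q_1$ are replaced by $C_j$, $ZC_j$, $Q_j$. For a regular character $\chi$ of $\Gamma$, we write $\Col_\epsilon(h)(\chi)$ for the value of the two components belonging to $\omega=\chi|_\mu$.

\begin{prop}\label{prop:Col} The following hold.
\begin{enumerate}
\item If $\chi$ has finite order and level $n\equiv\epsilon$, then $h\mapsto\Col_\epsilon(h)(\chi)$ factors through the two-dimensional space $H^1(K,V\otimes\chi^{-1})/H^1_f$.
\item $\cL_\epsilon$ is the direct sum of one line in each of the planes $e_\omega\cH^{(i)}$, and $\cH_p=\cL_0\oplus\cL_1$.
\end{enumerate}
\end{prop}
\begin{proof}
For $\col_\epsilon$ the first point follows from \eqref{eq:BK}. The value of \eqref{eq:dualcol} at $\chi$ is the cup product with an element of $\ell_\sigma(\LT\chi)=H^1_f(K,\LT\chi)$, so it vanishes on $H^1_f$ as well.

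For the second point it suffices to show that $\col_0$ and $\col_1$ are linearly independent over $\cF(C_1)$. By Lemma \ref{lem:most} both are non-zero at most of the $\chi$ for which $\theta=\LT\chi^{-1}$ has finite order. There they induce linear forms whose kernels are $\ell_1(\theta)$ and $\ell_\sigma(\theta)$, in some order. These are distinct by \eqref{eq:transversal}.
\end{proof}

\subsection{Comparison between the two signs}

\begin{thm}\label{thm:signs}
Let $j\geq1$ and let $M\subset H_p$ be a $Q_j$-subspace. The dimension $\partial(M)$ over $\cF(C_j)$ of the image of $\cF(C_j)\otimes_{Q_j}M$ in $\cH_p/\cL_\epsilon$ does not depend on $\epsilon$. Moreover $\partial(dM)=\partial(M)$ for $d\in D$.
\end{thm}
\begin{proof}
Denote the dimension by $\partial_\epsilon$, and let $m_1,\dots,m_r\in\bH_p$ span $M$. After adjoining $\mu_{p^j}$ to the coefficients, the extension $\cF(C_1)/\cF(C_j)$ is Galois, and its automorphisms are the twists by characters of $C_1/C_j$. Hence $\partial_\epsilon$ is the rank of the matrix $R_\epsilon$ over $\cO^\dagger_{o[\mu_{p^j}]}$ whose value at a character $\chi$ of $\Gamma/\mu$ has the rows
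$$\big(\Col_\epsilon(m_i)(\chi\eta)\big)_\eta,\qquad\eta\text{ running through the characters of }\Gamma/ZC_j.$$

Let $\mathfrak X$ be the variety of $K$-analytic characters of $\Gamma/\mu$. It is a closed smooth curve in the character space, and it is connected because it becomes an open disc over $\CC_p$ (cf. \cite{ST01}). For $\chi\in\mathfrak X$ the characters $\LT(\chi\eta)^{\pm1}$ have weight $0$ at $\sigma$. By Sen theory in families (cf. \cite{BC08}), over an affinoid in $\mathfrak X$ the family $\CC_\sigma(\LT(\chi\eta)^{-1})$ is the completed tensor product of $\CC_p$ with a line bundle with trivial action. So the lines $H^1(K,\CC_\sigma(\LT(\chi\eta)^{-1}))$ form a line bundle on $\mathfrak X$, and every $h\in\bH^{(1)}$ defines an analytic section $s(h)$ of it. We use $s$ in place of $\col_\epsilon$, also in \eqref{eq:dualcol}. This gives a matrix $R_{\mathfrak X}$ of analytic sections which does not depend on $\epsilon$.

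Let $\chi\in\mathfrak X$ lie in a sector on which $R_\epsilon$ converges and have level $n>j$ with $n\equiv\epsilon$. By Proposition \ref{prop:col}, the form $\col_\epsilon$ is a scalar multiple of $s$ at each $(\chi\eta)^{\pm1}$. If none of these multiples is zero, then $R_\epsilon(\chi)$ and $R_{\mathfrak X}(\chi)$ differ by an invertible diagonal matrix. So there is a non-zero $f\in\cO^\dagger_{o[\mu_{p^j}]}$ such that $f(\chi)\neq0$ implies
$$\operatorname{rank}R_{\mathfrak X}(\chi)=\operatorname{rank}R_\epsilon(\chi)=\partial_\epsilon.$$
By Lemma \ref{lem:most} all these conditions hold at some character of finite order. They then hold on an affinoid neighbourhood of it in $\mathfrak X$. Since $\mathfrak X$ is irreducible, $\partial_\epsilon$ is the generic rank of $R_{\mathfrak X}$.

The argument also shows that, for most $\chi$ of finite order, $\partial(M)$ is the dimension of the span of the $m_i$ in $\bigoplus_\eta H^1(K,V\otimes(\chi\eta)^{-1})/H^1_f$. This description is invariant under $D$.
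\end{proof}

\begin{cor}\label{cor:irrational}
We have $\partial(M)\geq\frac12\dim_{Q_j}M$. In particular $H_p\cap\cL_\epsilon=0$.
\end{cor}
\begin{proof}
The span of $M$ meets both $\cL_0$ and $\cL_1$ in dimension $\dim M-\partial(M)$, and $\cL_0\cap\cL_1=0$.
\end{proof}

\section{Semistability of the global classes}\label{sec:units}

\subsection{Global units}
We fix an embedding $\overline\QQ\subset\overline\QQ_p$. Our arithmetic input is the following combination of Brumer's theorem \cite{Bru67} with the theorem of Waldschmidt \cite{Wal81} and Roy \cite[Corollary 1]{Roy92}. Its application to isotypic components of unit groups follows \cite{Lau89} and \cite{Mak22}.

\begin{thm}\label{thm:roy}
Let $F$ be a number field and let $(\varepsilon_{ik})$ be an $l\times d$ matrix whose entries are $\overline\QQ$-linearly independent elements of $\overline\QQ\otimes o_F^\times$. Then $(\log_p\varepsilon_{ik})$ has rank at least $ld/(l+d)$.
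\end{thm}

Let $\Omega$ be a $D$-stable set of characters of $\mu$. Then $e_\Omega=\sum_{\omega\in\Omega}e_\omega$ is central in $\Lambda(D)$, and $\bU_\Omega=\Ind e_\Omega\bU_p$ is a direct summand of $\bU$ of rank $r(\Omega)=|\Omega|/(q-1)$.

\begin{prop}\label{prop:units}
We have $\rk H^1_{\Iw}(F_\infty,o(1))=\rk\bE=\frac12$, and $\rk(\bE\cap\bU_\Omega)\leq\frac12\rk\bU_\Omega$ for every $D$-stable $\Omega$.
\end{prop}
\begin{proof}
Let $h(\Omega)$ be the rank of the projection of $\bE$ to $\bU_\Omega$. By Lemma \ref{lem:harris} we can compute it over $F_n$ and ignore errors of size $O(p^{3n})$. The number of finite places of $F_n$ above $\Sigma$ is of this size, because $\mu_{p^n}\subset F_n$. So by Kummer theory we can replace the global $H^1(F_n,K(1))$ by $K\otimes o_{F_n}^\times$.

For a character $\eta$ of the central subgroup $\mu_{p-1}\subset G$, let $\Omega_\eta$ be the set of its $p+1$ extensions to $\mu$. Then $h(\Omega)=\sum_\eta h(\Omega\cap\Omega_\eta)$. Assume now that $\Omega\subset\Omega_\eta$ and put $\vartheta=|\Omega|/(p+1)$.

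Let $\rho\neq1$ run through the irreducible $\overline\QQ$-representations of $G/G_n$ on which $\mu_{p-1}$ acts by $\eta$. If $g\in G$ is not a scalar modulo $p$, then its centraliser in $G/G_n$ has order at most $p^{2n}$. The orthogonality relations and the Cauchy--Schwarz inequality give $\sum_\rho\dim\rho\,|\operatorname{tr}\rho(g)|=O(p^{3n})$. This applies to complex conjugation and to the elements of $\mu\setminus\mu_{p-1}$. Let $d_\rho=\dim e_\Omega\rho$, and let $l_\rho$ be the multiplicity of $\rho$ in $\overline\QQ\otimes o_{F_n}^\times$, which is the dimension of the invariants of complex conjugation. We conclude that
\begin{equation}\label{eq:average}
\sum_\rho\dim\rho\,\big(|l_\rho-\tfrac12\dim\rho|+|d_\rho-\vartheta\dim\rho|\big)=O(p^{3n}).
\end{equation}
In particular the $\eta$-part of $H^1_{\Iw}(F_\infty,o(1))$ has rank $\frac12r(\Omega_\eta)$, and $h(\Omega_\eta)\leq\frac12r(\Omega_\eta)$.

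Choose bases $(f_i)$ of $\Hom_G(\rho,\overline\QQ\otimes o_{F_n}^\times)$ and $(\xi_k)$ of $e_\Omega\rho$. The $f_i(\xi_k)$ are linearly independent by Schur's lemma. By Frobenius reciprocity, the multiplicity of $\rho$ in the image of the units in the $\Omega$-part of the semi-local cohomology is at least the rank of $(\log_pf_i(\xi_k))$. By Theorem \ref{thm:roy} it is at least $l_\rho d_\rho/(l_\rho+d_\rho)$. This function is $1$-Lipschitz in each variable, so \eqref{eq:average} gives $h(\Omega)\geq r(\Omega)/(1+2\vartheta)$. Hence
\begin{equation}\label{eq:half}
h(\Omega)\geq\tfrac12r(\Omega)
\end{equation}
whenever $\vartheta\leq\frac12$.

By Poitou--Tate duality, the images of $H^1(F_n,K(1))$ and $H^1(F_n,K)$ in the semi-local cohomology at $\Sigma$ are orthogonal complements. The Iwasawa cohomology of $o$ is the twist of that of $o(1)$. Let $\Omega^*=\{\omega^{-1}\chi_{\cyc}|_\mu:\omega\in\Omega\}$. Computing the rank of $\bE\cap\bU_\Omega$ in two ways, we obtain
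\begin{equation}\label{eq:PT}
h(\Omega_\eta)-h(\Omega_\eta\setminus\Omega)=r(\Omega)-h(\Omega^*).
\end{equation}
For $\Omega=\Omega_\eta$ this forces $h(\Omega_\eta)=\frac12r(\Omega_\eta)$ for all $\eta$, so $\rk\bE=\frac12$. If $\vartheta\leq\frac12$, then \eqref{eq:PT} and \eqref{eq:half} for $\Omega^*$ give \eqref{eq:half} for $\Omega_\eta\setminus\Omega$. So \eqref{eq:half} holds for all $D$-stable sets. Applying it to the complement of $\Omega$ finishes the proof.
\end{proof}

\subsection{Twisting by the Tate module}

\begin{defn}
A $D$-stable $Q_1$-subspace $M\subset H_p$ is called \textbf{elementary} if, for every $\omega$, the subspace $e_\omega M$ of $e_\omega H^{(1)}\oplus e_\omega H^{(2)}$ is zero, one of the two summands, their sum, or the graph of an isomorphism between them.
\end{defn}

\begin{prop}\label{prop:semistable}
Let $M$ be elementary and let $\bM\subset\bH$ be induced from the preimage of $M$ in $\bH_p$. Then $\rk(\bW\cap\bM)\leq\frac12\rk\bM$.
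\end{prop}
\begin{proof}
We invert $p$ and divide $\bU_p$ by its $\Lambda(\Gamma_1)$-torsion, which does not affect ranks. Let $V'=V(-1)$, with a basis $v_1,v_2$ of $\Gamma$-eigenvectors, and let $U_\omega=Q_1\otimes e_\omega\bU_p$. By \eqref{eq:twist} we have $H_p=\bigoplus_\omega(U_\omega v_1\oplus U_\omega v_2)$.

The space $M$ is a direct sum of some of the spaces $U_\omega v_i$ and of graphs of $K$-linear bijections $U_\omega v_1\to U_{\omega'}v_2$. Each $U_\omega v_i$ is used at most once. For each graph we draw an edge from $\omega$ to $\omega'$. This divides the characters of $\mu$ into cycles and paths $\Omega$, and $M=\bigoplus M_\Omega$ with $M_\Omega\subset U_\Omega\otimes V'$. We call $\nu=\dim M_\Omega/\dim U_\Omega$ the slope of $\Omega$. Along a path with $m$ vertices we use the bijections to identify the $U_\omega$ with a single $K$-vector space $U_0$. There are three cases.

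\begin{enumerate}[(a)]
\item $\nu=(m+1)/m$. Multiplication $M_\Omega\otimes\Sym^{m-1}V'\to U_\Omega\otimes\Sym^mV'$ is the tensor product of $U_0$ with the map
$$(f_i)_{0\leq i\leq m}\mapsto(f_iv_1+f_{i-1}v_2)_{1\leq i\leq m}.$$
An element of the kernel satisfies $f_mv_1^m=\pm f_0v_2^m$, and so it vanishes for degree reasons. Hence the map is bijective.
\item $\nu=(m-1)/m$. If $m=1$, then $M_\Omega=0$. Otherwise the contraction $M_\Omega\otimes(\Sym^{m-1}V')^*\to U_\Omega\otimes(\Sym^{m-2}V')^*$ is the tensor product of $U_0$ with the transpose of a map as in (a). So it is bijective.
\item $\nu=1$. One of the two projections $M_\Omega\to U_\Omega v_i$ is injective. Looking at leading coefficients, we see that $M_\Omega\otimes\Sym^dV'\to U_\Omega\otimes\Sym^{d+1}V'$ is injective for all $d$.
\end{enumerate}

The union $\Omega_{\geq t}$ of the components of slope $\geq t$ is $D$-stable. We filter $\bU$ by the $\bU_{\Omega_{\geq t}}$, and we give $\bE$, $\bH=\bU\otimes V'$ and $\bW'=\bW\cap\bM$ the induced filtrations. Then $\gr_\nu\bW'$ lies in both $\gr_\nu\bM$ and $\gr_\nu\bE\otimes V'$. The injections above remain injective after induction. Comparing ranks, with $d\to\infty$ in case (c), gives $\rk\gr_\nu\bW'\leq\nu\rk\gr_\nu\bE$. By Proposition \ref{prop:units},
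$$\rk\bW'\leq\int_0^\infty\rk(\bE\cap\bU_{\Omega_{\geq t}})\,dt\leq\frac12\int_0^\infty\rk\bU_{\Omega_{\geq t}}\,dt=\frac12\rk\bM.\qedhere$$
\end{proof}

\section{Vanishing of the signed Selmer groups}\label{sec:vanishing}

We fix $j\geq n_0$ and put $G'=ZS_j$ and $\cF=\cF(S_j)$. The group $G'$ is open and normal in $G$, and $G'\cap D=ZC_j$. Choose representatives $g_v$ of the double cosets $v\in G'\backslash G/D$. The group $G$ acts semilinearly on the $\cF$-vector space
$$\cH:=\cF\otimes_{\Lambda(G')}\bH=\bigoplus_vg_v\big(\cF\otimes_{\cF(C_j)}\cH_p\big).$$
The subspace $\cW=\cF\otimes_{\Lambda(G')}\bW$ is $G$-stable, and $\dim\cW=\frac12\dim\cH$ by Proposition \ref{prop:units}.

\subsection{Rational obstructions}
\begin{defn}
A \textbf{local condition} is a family $\cL=(\cL_v)_v$ of $\cF(C_j)$-subspaces of $\cH_p$, each of which is spanned by elements of the image of $\cO(C_j)\ps X\otimes\bH_p$. A \textbf{rational family} is a family $M=(M_v)_v$ of $Q_j$-subspaces of $H_p$. We write $[\cL]$ (resp. $[M]$) for the $\cF$-span of all $g_v\cL_v$ (resp. $g_vM_v$) in $\cH$.
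\end{defn}

\begin{prop}\label{prop:hall}
Let $\cL$ be a local condition and let $M$ be the largest rational family with $[M]\subset\cW+[\cL]$. Then $\cW\cap[\cL]\subset[M]$, and
$$\dim(\cW\cap[\cL])=\dim(\cW\cap[M])-\dim\frac{[M]}{[M]\cap[\cL]}.$$
\end{prop}
\begin{proof}
We prove the inclusion one component $v$ at a time. After translating by $g_v^{-1}$ we can assume that $g_v=1$. For $k\geq j$, the space $\cH=\cF(P_k)\otimes_{\Lambda(ZP_k)}\bH$ decomposes further as
\begin{equation}\label{eq:mackey}
\cH=\bigoplus_{g}\cF(P_k)\otimes_{\cF(P_k\cap gC_jg^{-1})}g\cH_p.
\end{equation}
Here $g$ runs through representatives of $ZP_k\backslash G/D$, chosen in the sets $S_jg_{v'}$. The space $[\cL]$ is the direct sum of the $\cF(P_k)\,g\cL_{v'}$.

Let $\pr_k$ be the projection to the summand $\cF(P_k)\otimes_{Q_j}H_p$ of $g=1$, and put $N_k=\pr_k(\cW\cap[\cL])$. For $n\in N_k$ we have $n=\sum_{u\in P_k/P_{k+1}}u\pr_{k+1}(u^{-1}n)$. So $N_k\subset\cF(P_k)N_{k+1}$. The dimensions of the $N_k$ over $\cF(P_k)$ are thus non-decreasing and bounded, and these inclusions are equalities for all $k$ from some $k_0$ on. In a fixed basis of $H_p$, the reduced echelon basis of $N_k$ is then independent of $k\geq k_0$. By Lemma \ref{lem:intersection} there is a subspace $N\subset\cH_p$ with
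$$N_{k_0}=\cF(P_{k_0})N,\qquad N_j\subset\cF N.$$
It remains to show that $N$ lies in the span of $M_v$.

Put $k=k_0+j$, and let $\cL'$ be the sum of the components of $[\cL]$ in \eqref{eq:mackey} with $g\notin ZP_{k_0}D$. Every $n\in N$ is of the form $\pr_{k_0}(\xi)$ with $\xi\in\cW\cap[\cL]$, and then $\xi-n\in\cL'$. Hence $N\subset\cW+\cL'$.

Let $g\notin ZP_{k_0}D$. If $g\delta g^{-1}$ lay in $\ZZ_p\delta+p^{k_0}\mathfrak n$, it would be $\equiv\pm\delta\bmod p^{k_0}$, and $g$ would lie in $G_{k_0}D\subset ZP_{k_0}D$. So the $\mathfrak n$-component of $g\delta g^{-1}$ has valuation $s<k_0$. It follows that
$$P_k\cap gC_jg^{-1}=\exp(\ZZ_p\xi_g),\qquad\xi_g=p^{k-s}g\delta g^{-1}\in\mathfrak p_k\setminus\mathfrak p_{k+1}.$$
Let $\cK\subset\cF(P_k)$ be as in Lemma \ref{lem:disjoint}. By part (i) of that lemma, $\cW+\cL'$ is spanned over $\cF(P_k)$ by elements of $\cK\otimes_{\Lambda(ZP_k)}\bH$. So it is cut out by $\cF(P_k)$-linear forms $\lambda$ which are defined over $\cK$.

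Write $n\in N$ as $\sum a_lh_l$, with $h_l\in H_p$ and with $a_l\in\cF(C_j)$ linearly independent over $Q_j$. For each $\lambda$ we have $\sum a_l\lambda(h_l)=0$, and so $\lambda(h_l)=0$ by Lemma \ref{lem:disjoint} (ii). Thus $h_l\in\cW+\cL'\subset\cW+[\cL]$, which means that $h_l\in M_v$. This proves the inclusion.

The local condition spanned by $\cL$ and $M$ gives rise to the same family $M$. The inclusion for this condition reads $\cW\cap([\cL]+[M])\subset[M]$. Since $[M]\subset\cW+[\cL]$, the map $\cW\cap[M]\to[M]/([M]\cap[\cL])$ is therefore surjective. Its kernel is $\cW\cap[\cL]$.
\end{proof}

\subsection{Specialising to the signed conditions}

\begin{thm}\label{thm:vanishing}
For every family of signs $(\epsilon_v)_v$ we have $\cH=\cW\oplus[(\cL_{\epsilon_v})_v]$.
\end{thm}
\begin{proof}
The $\cL_{\epsilon_v}$ form a local condition, because $\Col_\epsilon$ is defined over $\cO(C_1)\ps X$. By dimensions it suffices to show that the intersection is zero. For a rational family $M$ put
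$$\phi(M)=\dim(\cW\cap[M])-\sum_v\partial(M_v).$$
By Proposition \ref{prop:hall} and Theorem \ref{thm:signs}, the dimension of the intersection is a value of $\phi$. So we have to show that $\phi\leq0$. The signs no longer appear in this statement.

We have $\phi(M+M')+\phi(M\cap M')\geq\phi(M)+\phi(M')$. Hence there is a smallest family at which $\phi$ is maximal. The group $G$ permutes the subspaces $[M]$, and it preserves $\phi$ by Theorem \ref{thm:signs}. So all members of this smallest family are equal to one $D$-stable $Q_1$-subspace of $H_p$, which we again denote by $M$.

We claim that no projection of $M$ to a plane $e_\omega H^{(i)}$ is a line. By Corollary \ref{cor:irrational}, the span of such a line would meet $\cL_0$ trivially. The kernel $M'\subsetneq M$ of the projection would then satisfy $\cF(C_j)M'\cap\cL_0=\cF(C_j)M\cap\cL_0$. This gives $\partial(M)-\partial(M')=\dim_{Q_j}M/M'$ and hence $\phi(M')\geq\phi(M)$, contradicting minimality.

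Consequently each $e_\omega M$ is of one of the types allowed in an elementary subspace, or it has dimension $3$ over $Q_1$. Replacing the latter components by $e_\omega H_p$, we obtain an elementary subspace $M^\sharp\supset M$. By Corollary \ref{cor:irrational}, the image of $\cF(C_1)e_\omega M$ in $\cH_p/\cL_0$ has $\cF(C_1)$-dimension at least $\lceil\frac12\dim_{Q_1}e_\omega M\rceil$. Thus $\partial(M)\geq\frac12\dim_{Q_j}M^\sharp$, and Proposition \ref{prop:semistable} gives
$$\phi(M)\leq\dim(\cW\cap[M^\sharp])-\tfrac12\dim[M^\sharp]\leq0.\qedhere$$
\end{proof}

\section{Descent to the finite layers}\label{sec:descent}

We keep the notation of Section \ref{sec:vanishing}. Implied constants may depend on $j$ and on auxiliary choices, but not on the parameters $n$, $l$, $\zeta$ below.

\subsection{The maps $\Phi_\Pi$}
Fix a surjection $\Lambda(G')^r\to\bW$. The bimodule $\Lambda(G')g_v\Lambda(\Gamma_1)\subset\Lambda(G)$ is free of rank $p^{j-1}$ over $\Lambda(G')$. For a right $\Lambda(G')$-module $\Pi$ we put $\Pi_v=\Pi\otimes_{\Lambda(G')}\Lambda(G')g_v\Lambda(\Gamma_1)$. Suppose that signs $(\epsilon_v)_v$ are given and that the action of $\Lambda(\Gamma_1)$ on each $\Pi_v$ is extended to $A$. Then we have a map
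$$\Phi_\Pi\colon\Pi^r\to\Pi\otimes_{\Lambda(G')}\bH=\bigoplus_v\Pi_v\otimes_{\Lambda(\Gamma_1)}\bH_p\xrightarrow{(\Col_{\epsilon_v})_v}\bigoplus_v\Pi_v^{2(q-1)}.$$
Theorem \ref{thm:vanishing} says that $\Phi_\cF$ is surjective.

Let $\Pi$ be a finite-dimensional representation of $S_j/S_n$, and let $\Pi[x]$ be its extension to $G'$ on which $X$ acts by $x$. Then $\Pi[x]_v$ is a sum of characters $(x,y)$ of $\Gamma_1$ with $(1+y)^{p^{n-1}}=1$, which we call \emph{weights}. On regular weights we let $A$ act by evaluation. For $t\geq1$ we define $\Phi^{(t)}_{\Pi[x]}$ in the same way as $\Phi_{\Pi[x]}$, but in the target we only keep the weights for which $1+y$ has order at least $p^{n-t}$. For the group algebra of $S_j/S_n$ this discards the proportion $p^{-t}$ of the target.

\begin{lem}\label{lem:inner}
For all signs $(\epsilon_v)_v$ and all $t$ there is $x_0\in p\ZZ_p$ such that, for $\Pi=K[S_j/S_n]$, the cokernel of $\Phi^{(t)}_{\Pi[x_0]}$ has dimension $O(p^{2n})$.
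\end{lem}
\begin{proof}
The map $\Phi_\cF$ is defined over $\cO(S_j)\ps X$. Truncating a section of it, we find a map $\Xi$ over this ring with $\Phi\circ\Xi\equiv p^{m_0}X^d\bmod X^{d+1}$ for some $m_0$ and $d$. Put $x_0=p^{m_0+1}$. The specialisation $\Phi_{x_0}$ at $X=x_0$ is then a map over $\cO(S_j)$ whose cokernel is killed by some $p^m$.

Only finitely many elements $f\in A$ enter the definition of $\Phi$. For $e$ large we can write each of them as
$$Y^ef(x_0,Y)=f_0+p^{m+t+1}f_1,\qquad f_0\in o\ps Y,\quad f_1\in o\ps{Y,p/Y^3}.$$
Using the $f_0$ in place of the $f$, we obtain a map $\Phi_0\colon\Lambda(S_j)^r\to\mathbf N$ of finite free $\Lambda(S_j)$-modules. Over $\cO(S_j)$ it is congruent to $Y^e\Phi_{x_0}$ modulo $p^{m+t+1}$, and $Y$ acts invertibly on the target. Hence there is $s\in\Lambda(S_j)\setminus p\Lambda(S_j)$ such that
$$p^ms\,n_i\in\operatorname{im}\Phi_0+p^{m+t+1}\mathbf N$$
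for all elements $n_i$ of a basis of $\mathbf N$.

Let $\cN$ be the image of $o[S_j/S_n]\otimes\mathbf N$ in the target of $\Phi^{(t)}$. It is a module over the quotient of $o[Y]$ by a product of $t$ cyclotomic polynomials. The conductor of this ring in its normalisation contains $p^t$, because any two of the polynomials generate an ideal containing $p$. So $p^tf_1$ preserves $\cN$ for large $n$. Let $\cN'$ be the image of $\cN$ in the vector space $\coker(Y^e\Phi^{(t)})$. It follows that $\xi s\otimes n_i$ maps into $p\cN'$ for all $\xi\in o[S_j/S_n]$. Thus $\cN'/p$ is a quotient of boundedly many copies of $\FF[S_j/S_n]/\FF[S_j/S_n]s$. The latter has dimension $O(p^{2n})$, by Lemma \ref{lem:count} applied to the symbol of $s$.
\end{proof}

\subsection{Moving the central character}
Lemma \ref{lem:inner} concerns one fixed central character, while we need central characters of large finite order. For a linear form $\lambda\colon p^j\mathfrak{sl}_2(\ZZ_p)\to p\ZZ_p$ we put
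$$J_\lambda=\{\exp(\xi)z^m:\ \xi\in p^j\mathfrak{sl}_2(\ZZ_p),\ m\equiv-\lambda(\xi)\bmod p^j\}.$$
This is a uniform group with $G'=ZJ_\lambda$, and it only depends on $\lambda\bmod p^j$. It has a basis $z^{p^j},h_1,h_2,h_3$, where $h_i=\exp(\xi_i)z^{-\lambda(\xi_i)}$ for a basis $(\xi_i)$ of $p^j\mathfrak{sl}_2(\ZZ_p)$.

For a root of unity $\zeta$ of order $p^{l+j}$, let $\Pi(\lambda,\zeta)$ be the quotient of the group algebra $K(\zeta)[G'/J_\lambda^{p^l}]$ by the relation $[z]=\zeta$. It has dimension $p^{3l}$. Its restriction to $S_j$ is induced from the character $\exp(p^l\xi)\mapsto\zeta^{p^l\lambda(\xi)}$ of $S_{j+l}$. Hence
\begin{equation}\label{eq:sectors}
\bigoplus_{\lambda\bmod p^j}\Pi(\lambda,\zeta)\cong K(\zeta)[S_j/S_{2j+l-1}][\zeta-1].
\end{equation}
Put $\lambda_v=\lambda(p^jg_v\delta g_v^{-1})$ and $i_v=\min(v_p(\lambda_v),j-1)$. The weights of $\Pi(\lambda,\zeta)_v$ satisfy $(1+y)^{p^{j+l-1}}=\zeta^{p^l\lambda_v}$. So all of them have level $2j+l-i_v$.

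Let $b_i=[h_i]-1$ and let $N\geq2p^j$ be an integer. We filter $\Lambda(G')[1/X]$ by giving the monomial $aX^ib_1^{\alpha_1}b_2^{\alpha_2}b_3^{\alpha_3}$ the degree $Nv_p(a)+i+p^j|\alpha|$. On $\Lambda(J_\lambda)$ this is, up to scaling, the filtration of \cite[Theorem 4.5]{ST03}, whose graded ring is a polynomial ring. We obtain $\Lambda(G')$ by adjoining the central element $X$, and $X^{p^j}$ has the same symbol as $[z^{p^j}]-1$. So the completion $\cR_N$ of $\Lambda(G')[1/X]$ has the graded ring $\FF[\bar p,\bar X^{\pm1},\bar b_1,\bar b_2,\bar b_3]$. In particular $\cR_N$ is a noetherian domain. Let $\cR_N^+$ be its part of degree $\geq0$ and put $\cR=\cR_{2p^j}$.

\begin{lem}\label{lem:R} The following hold.
\begin{enumerate}
\item The action of $\Lambda(\Gamma_1)$ on $\cR_v$ extends continuously to $A$.
\item Let $l$ be large and $\Pi=\Pi(\lambda,\zeta)$. For $x$ close to $\zeta-1$, the action of $\Lambda(G')$ on $\Pi|_{S_j}[x]$ extends continuously to $\cR$, and each element of $\cR$ acts by a continuous function of $x$.
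\item For $0\neq f\in\cR$ we have $\dim\Pi/\Pi f=O(p^{2l})$.
\end{enumerate}
\end{lem}
\begin{proof}
On the $X$-adically complete lattice $\cR^+_v$, the operators $p$ and $[c^{p^{j-1}}z^{-\lambda_v}]-1$ are divisible by $X^{p^j}$. Therefore
$$(X\pm\beta Y)^{p^{j-1}}\equiv X^{p^{j-1}}\pm\beta^{p^{j-1}}\big((1+X)^{\lambda_v}-1\big)\pmod{X^{p^j}}.$$
Since $\beta\bmod p\notin\FF_p$, for both signs this is $X^{p^{i_v}}$ times an automorphism of the lattice. So $\varpi$ is invertible and topologically nilpotent on $\cR_v$, while $(\varpi'/\varpi)^{\pm1}$ and $p/\varpi^3$ are power bounded. This proves the first point.

For $x$ close to $\zeta-1$, each $t_i=b_i/X^{p^j}$ is diagonal in a basis which does not depend on $x$, and its eigenvalues are integral. Hence the ordered monomials in the $t_i$ are uniformly bounded. The series defining the elements of $\cR_N$ thus converge uniformly as soon as $|p|\leq|\zeta-1|^N$. This gives the second point.

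For the third point we can assume that some coefficient of $f$ is a unit. After enlarging $N$ and multiplying by a power of $X$, we have $f\in\cR_N^+$, and its image in $\cR_N^+/X=\FF[p/X^N,t_1,t_2,t_3]$ is a non-zero polynomial in the $t_i$. For large $l$, the image $\Pi^+$ of $\cR_N^+$ in the algebra $\Pi$ is an $o[\zeta]$-lattice. In $\Pi^+/X$ the element $p/X^N$ vanishes, and each $t_i$ satisfies a monic equation of degree $p^l$. By Lemma \ref{lem:count} the module $\Pi^+/\Pi^+f$ has $O(p^{2l})$ generators.
\end{proof}

\begin{prop}\label{prop:sector}
For all signs $(\epsilon_v)_v$ and all $\lambda$, the cokernel of $\Phi_{\Pi(\lambda,\zeta)}$ has dimension $O(p^{2l})$.
\end{prop}
\begin{proof}
By Lemma \ref{lem:R} we have a map $\Phi_\cR$ of finite free $\cR$-modules. Its base change to $\Pi[x]:=\Pi(\lambda,\zeta)|_{S_j}[x]$ is $\Phi_{\Pi[x]}$, for $x$ close to $\zeta-1$. If $\Phi_\cR$ is surjective over the skew field of fractions of $\cR$, then some $f\neq0$ multiplies a basis of the target into the image. The claim then follows from Lemma \ref{lem:R} (3).

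Assume that it is not surjective. Then some linear form on the target vanishes on the image and takes a value $f\neq0$. This gives $\dim\coker\Phi_{\Pi[x]}\geq\dim\Pi[x]f$. By Lemma \ref{lem:R} and semicontinuity of the rank, the right-hand side is at least $p^{3l}-O(p^{2l})$ for all $x$ close to $\zeta-1$. Put $n=2j+l-1$. By \eqref{eq:sectors} we can fix $t$, independently of $l$, such that passing to $\Phi^{(t)}$ discards at most $\frac13p^{3l}$ dimensions. For large $l$ we obtain
\begin{equation}\label{eq:large}
\dim\coker\Phi^{(t)}_{\Pi[x]}\geq\tfrac12p^{3l}
\end{equation}
for all $x$ close to $\zeta-1$.

Let $y$ run through the weights which are kept. The entries of $\Phi^{(t)}_{\Pi[x]}$ are rigid analytic in $x$ on the affinoid
$$\{x:\ |x|\leq|\zeta_{p^n}-1|\text{ and }|x\pm\beta y|\geq|y|\text{ for all }y\},$$
on which all $(x,y)$ are regular. This is a closed disc with finitely many open discs removed, so it is connected. It contains $\zeta-1$ and $p\ZZ_p$. Hence \eqref{eq:large} also holds at the point $x_0$ of Lemma \ref{lem:inner}. In view of \eqref{eq:sectors} this contradicts that lemma.
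\end{proof}

\subsection{Computing the Selmer corank}

\begin{thm}\label{thm:main}
We have $\operatorname{corank}_{\ZZ_p}\Sel_{p^\infty}(E/F_n)=o([F_n:\QQ])$.
\end{thm}
\begin{proof}
The corank is the dimension of the kernel of
$$\operatorname{loc}\colon H^1(F_n,V)\to\bigoplus_{\mathfrak P\mid p}H^1(F_{n,\mathfrak P},V)/H^1_f.$$
The target has dimension $[F_n:\QQ]$. The source has dimension $[F_n:\QQ]+O(p^{3n})$, by Proposition \ref{prop:units}, twisting and Lemma \ref{lem:harris}. So it suffices to bound the cokernel.

For a representation $\Pi$ of a finite quotient of $G'$, let $d(\Pi)$ be the dimension of the cokernel of
$$\Pi\otimes_{\Lambda(G')}\bW\to H^1\big(\QQ_p,(\Pi\otimes_{\Lambda(G')}\Lambda(G))\otimes V\big)/H^1_f.$$
This function is additive. It satisfies $d(\Pi)\leq[G:G']\dim\Pi$ and $\dim\coker(\operatorname{loc})\leq d(K[G'/G_n])$. By Shapiro's lemma the target is the sum of the spaces $H^1(K,V\otimes\chi^{-1})/H^1_f$, where $\chi$ runs through the extensions to $\Gamma$ of the weights of all $\Pi_v$. It has the same dimension as the target of $\Phi_\Pi$.

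Take $\Pi=\Pi(\lambda,\zeta)$ and $\epsilon_v=l-i_v$, so that all weights of $\Pi_v$ have level $\equiv\epsilon_v$. By Proposition \ref{prop:Col} (1), the map $\Phi_\Pi$ factors through the map above. There are only finitely many $\lambda\bmod p^j$ and families of signs. So Proposition \ref{prop:sector} gives $d(\Pi(\lambda,\zeta))=O(p^{2l})$ uniformly.

After extending scalars, $K[G'/G_n]$ is the sum of the modules $K[S_j/S_n][\zeta-1]$ over $\zeta\in\mu_{p^{n-1}}$. Suppose that $\zeta$ has order $p^{l+j}>p^{n-j}$. Then $n\leq2j+l-1$, so the module is a direct summand of \eqref{eq:sectors} and contributes $O(p^{2n})$. The remaining $\zeta$ make up the proportion $p^{1-j}$. Hence
$$\dim\coker(\operatorname{loc})\leq p^{1-j}[F_n:\QQ]+O(p^{3n}).$$
Since $j$ was arbitrary, the theorem follows.
\end{proof}

\subsection{The Tate--Shafarevich group}

\begin{lem}\label{lem:kummer}
For $n\geq1$, the restriction to $K_{n+2}$ of any class in $H^1(K_n,E[p])$ lies in the image of $E(K_{n+2})/p$.
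\end{lem}
\begin{proof}
By Tate duality we have to show that corestriction to $K_n$ kills the image of $E(K_{n+2})/p$. Over $K_1$ we have $E[p]\cong\mu_p^2$. By Cartier duality each projection $E[p]\to\mu_p$ extends over $o_{K_1}$, and it is trivial on the special fibre since $E$ is supersingular. So the components of a Kummer class are represented by units of $K_{n+2}$ which are $\equiv1$ modulo a uniformiser of $K_1$. These lie in the step $q^{n+1}$ of the unit filtration.

Put $e=[K_n:K]$. The Herbrand functions satisfy
$$\psi_{K_{n+2}/K}(n+1)=q^{n+1}-1,\qquad\psi_{K_n/K}(n+1)=q^n-1+e\geq2e.$$
By \cite[V, \S6]{Ser79} the norm to $K_n$ of such a unit is $\equiv1\bmod p^2$. It is therefore a $p$-th power.
\end{proof}

\begin{cor}\label{cor:sha}
The quotient of $\Sha(E/F_n)[p^\infty]$ by its maximal divisible subgroup needs at least $(p^{-8}-o(1))[F_n:\QQ]$ generators.
\end{cor}
\begin{proof}
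The global Euler characteristic formula gives $\dim H^1(F_{n-2},E[p])\geq[F_{n-2}:\QQ]$. The classes which vanish at all places above $\Sigma\setminus\{p\}$ form a subspace of codimension $O(p^{3n})$. By Lemma \ref{lem:kummer} restriction maps this subspace into $\Sel_p(E/F_n)$, and the kernel has bounded dimension. Hence
$$\dim\Sel_p(E/F_n)\geq p^{-8}[F_n:\QQ]-O(p^{3n}).$$
The number of generators in question is $\dim\Sel_p(E/F_n)-2-\operatorname{corank}\Sel_{p^\infty}(E/F_n)$. The claim now follows from Theorem \ref{thm:main}.
\end{proof}

\end{document}
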